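\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\co}{\mathrm{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\ke}{\mathcal{E}}
\newcommand{\kq}{\mathcal{Q}}
\newcommand{\kv}{\mathcal{V}}

\begin{document}

\title{Zero-cycles on cubic threefolds and curves of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Cubic hypersurfaces, intermediate Jacobians, decomposition of the diagonal}
\subjclass[2020]{14C25, 14E08, 14K30}

\begin{abstract}
We show that a smooth complex cubic threefold is universally $\CH_0$-trivial if and only if its intermediate Jacobian contains a curve of odd degree. One such curve therefore forces the integral Hodge conjecture for all curve classes on the intermediate Jacobian. An elliptic curve of odd degree is enough. This Hodge-theoretic condition holds on a dense subset of the moduli space, and for a dense set of hyperplane sections of a general cubic fourfold containing a plane.
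\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the decomposition of the diagonal of a cubic threefold and its relation to curves in the intermediate Jacobian. The method is a count of the secant lines to a one-parameter family of curves on the cubic.

\smallskip

A smooth projective variety $X$ is \emph{universally $\CH_0$-trivial} if $\deg:\CH_0(X_L)\to\ZZ$ is an isomorphism for every field $L\supseteq\CC$. Equivalently, $X$ has an integral Chow decomposition of the diagonal. Every stably rational variety has this property.

The rationality problem for cubic fourfolds has changed considerably since Macr\`i and Stellari \cite{MS} related Kuznetsov's conjecture \cite{Ku} to the variety of lines of a cubic containing a plane. The very general cubic fourfold is irrational \cite{KKPY}. Rationality of cubics containing a plane is treated in \cite{Si}, and counterexamples to Kuznetsov's conjecture are announced in \cite{O}. Much less is known about stable rationality. Voisin \cite{V2} proved that a special cubic fourfold whose discriminant is not divisible by $4$ is universally $\CH_0$-trivial. The very general cubic fourfold is not covered, and neither is the very general one containing a plane, which was studied in \cite{ACP}.

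\smallskip

Let now $X\subseteq\PP^4$ be a smooth cubic threefold. Its \emph{intermediate Jacobian} $(J(X),\theta)$ is a principally polarized abelian fivefold, and $X$ is irrational \cite{CG}. The \emph{degree} of a curve $C\subseteq J(X)$ is $\theta\cdot C$. The closest earlier result is the following one from \cite{V2}.

\begin{thm}\label{thm:Voisin} {\bf (Voisin)}
A smooth cubic threefold $X$ is universally $\CH_0$-trivial if and only if the minimal class $\theta^4/4!\in\co^8(J(X),\ZZ)$ is algebraic.
\end{thm}

Voisin verified this condition on a countable union of subvarieties of codimension at most $3$ in the moduli space, by means of isogenies of odd degree to Jacobians. Engel, de Gaay Fortman and Schreieder \cite{EFS} showed that it fails for very general $X$. On the other hand, Tschinkel and Zhang \cite{TZ} found smooth cubic threefolds which are stably rational.

In dimension four, one Hodge class of the right parity is enough to decompose the diagonal. Theorem \ref{thm:Voisin} asks instead for a cycle in a prescribed class, whose support must generate all of $J(X)$.

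\begin{qn}\label{qn:main}
Is universal $\CH_0$-triviality of a cubic threefold also governed by a single parity? Can it be forced by a small piece of the Hodge structure?
\end{qn}

Both answers are positive.

\begin{thm}\label{thm:main1}
For a smooth cubic threefold $X$, the following are equivalent:
\begin{itemize}
\item[(a)] $J(X)$ contains a curve of odd degree;
\item[(b)] $X$ is universally $\CH_0$-trivial;
\item[(c)] every integral Hodge class in $\co^8(J(X),\ZZ)$ is algebraic.
\end{itemize}
\end{thm}

The new implication is (a)$\Rightarrow$(b). The curve need not generate $J(X)$, and its class need not be proportional to the minimal class. For example, it may be an elliptic curve, with no hypothesis on the complementary abelian fourfold. This conclusion is special to intermediate Jacobians of cubics. Indeed, let $E$ be an elliptic curve and $A$ a very general principally polarized abelian fourfold. Then $E\times A$ contains a curve of degree one, but its minimal class is not algebraic, because that of $A$ is not \cite{EFS}.

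\medskip

Containing an elliptic curve of odd degree is a condition on the Hodge structure alone. It means that $\co^3(X,\ZZ)$ has a rank-$2$ sub-Hodge structure $\langle u,v\rangle$ with $u\cdot v$ odd. We call such an $X$ \emph{odd special}. The second result says that these threefolds are abundant.

\begin{thm}\label{thm:main2}
{\rm (i)} The moduli space of smooth cubic threefolds contains a countable union of subvarieties of codimension $4$, dense in the Euclidean topology, whose points are odd special, and hence universally $\CH_0$-trivial.

{\rm (ii)} Let $Y\subseteq\PP^5$ be a general cubic fourfold, or a general cubic fourfold containing a plane. Then $(\PP^5)^\vee$ contains a countable union of curves, dense in the Euclidean topology, along which the smooth hyperplane sections of $Y$ are odd special.
\end{thm}

These results fall short of the problem that motivates them. We do not decide whether the very general cubic fourfold, with or without a plane, is stably rational or universally $\CH_0$-trivial. Remark \ref{rmk:fourfolds} explains what is missing. Nor do we claim that odd special threefolds are stably rational.

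\medskip

The use of secant lines is not new. Hassett and Tschinkel \cite{HT} computed the degree of the rational map from the symmetric square of a surface to a cubic fourfold containing it. Voisin's theorem on special cubic fourfolds rests on the parity of that degree. On a threefold we apply the same construction fibrewise to a family of curves. The main point is that the resulting count has the parity of the degree of the Abel--Jacobi image of the family.

\medskip

The paper is organized as follows. In Section \ref{sec:prelim} we turn a map from a curve $C$ to $J(X)$ into a smooth surface in $C\times X$. Section \ref{sec:secants} counts the secant lines to its fibres and proves Theorem \ref{thm:main1}. Section \ref{sec:elliptic} contains the consequences for abelian subvarieties and the proof of Theorem \ref{thm:main2}. The ground field is $\CC$, and Chow groups have integral coefficients.

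\section{The geometric setting and families of curves}\label{sec:prelim}

Throughout, $X\subseteq\PP^4=\PP(V)$ is a smooth cubic threefold, $H$ is its hyperplane class, and $J=J(X)$. We identify $\co_1(J,\ZZ)$ with $\co^3(X,\ZZ)$. Then $\theta$ is, up to sign, the intersection form.

\subsection{Zero-cycles}\label{subsec:zero}

Fix a point $o\in X(\CC)$. As $X$ is rationally connected, $\CH_0(X)=\ZZ\,o$. Put $L=\CC(X)$ and let $\eta\in X(L)$ be the generic point. By \cite[Lemma 1.3]{ACP}, $X$ is universally $\CH_0$-trivial if and only if $\eta=o$ in $\CH_0(X_L)$. The next two facts are standard.

\begin{lem}\label{lem:zero}
{\rm (i)} We have $2(\eta-o)=0$ in $\CH_0(X_L)$.

{\rm (ii)} Let $L'\supseteq\CC$ be a field and $\xi\subseteq X_{L'}$ a subscheme of length $2$. If $x\in X(L')$ lies on the line spanned by $\xi$ but not on $\xi$, then $[\xi]+x=3o$ in $\CH_0(X_{L'})$.
\end{lem}

\begin{proof}
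By \cite[Appendix B]{CG} and resolution of indeterminacies, there is a generically finite morphism $\psi:X'\to X$ of degree $2$ with $X'$ smooth, projective and rational. The class $\psi^*(\eta-o)$ has degree zero, so it vanishes. Pushing it forward gives (i).

For (ii), let $\lambda$ be the line. Its intersection product with the divisor $X\subseteq\PP^4$ is $H^3=3o$ in $\CH_0(X_{L'})$. If $\lambda\not\subseteq X_{L'}$, this product is $[\xi]+x$. Otherwise it is the class of a divisor of degree $3$ on $\lambda\cong\PP^1$, which is again $[\xi]+x$.
\end{proof}

\subsection{From curves in the intermediate Jacobian to surfaces}\label{subsec:surfaces}

Let $C$ be a smooth connected projective curve and $\varphi:C\to J$ a morphism. The map $\varphi_*:\co_1(C,\ZZ)\to\co^3(X,\ZZ)$ defines an integral Hodge class
\[
\zeta\in\co^1(C,\ZZ)\otimes\co^3(X,\ZZ)\subseteq\co^4(C\times X,\ZZ).
\]
Write $\zeta=\sum_i(a_i\otimes u_i+b_i\otimes v_i)$, where $a_i,b_i$ is a symplectic basis of $\co^1(C,\ZZ)$. Then $\zeta^2=-2\sum_i u_i\cdot v_i$, while $\deg\varphi^*\theta=\pm\sum_i u_i\cdot v_i$. In particular,
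\begin{equation}\label{eqn:zeta}
\tfrac12\zeta^2\equiv\deg\varphi^*\theta\pmod 2.
\end{equation}

We use the following theorem of Voisin \cite{V1}. Suppose a smooth projective fourfold is fibred over a curve, with fibres cubic threefolds having at most one singular point, which is a node. Then its integral Hodge classes of degree $4$ are algebraic. Only the constant family $C\times X\to C$ is needed here.

\begin{prop}\label{prop:surface}
There is a smooth closed surface $S\subseteq C\times X$, possibly disconnected or empty, such that every component of $S$ dominates $C$ and the K\"unneth component of $[S]$ in $\co^1(C)\otimes\co^3(X)$ is $\zeta$.
\end{prop}

\begin{proof}
By Voisin's theorem, $\zeta$ is the class of a cycle of codimension $2$. We smooth this cycle by Kleiman's method \cite{Kl}.

For an irreducible surface $Z\subseteq C\times X$ one has $c_1(\ko_Z)=0$ and $c_2(\ko_Z)=-[Z]$. So $\zeta=c_2(\gamma)$ for some $\gamma\in K_0(C\times X)$ with $c_1(\gamma)=0$. Every vector bundle is a quotient of a sum of line bundles, with locally free kernel. Hence we can write $\gamma=[\ke]-\sum_j[\mathcal{L}_j]$, where $\ke$ is a vector bundle of rank $r\geq2$ and the $\mathcal{L}_j$ are line bundles. Let $\ke'$ be a globally generated twist of $\ke$ by a line bundle. Then $c_2(\ke')-\zeta$ is a sum of products of divisor classes. Such products have no component in $\co^1(C)\otimes\co^3(X)$, because $\co^1(X)=0$.

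The locus where $r-1$ general sections of $\ke'$ are dependent is empty or of pure codimension $2$, and has class $c_2(\ke')$. It is smooth outside a subset of codimension at least $6$ in $C\times X$, so it is smooth. Finally, discard its components contained in fibres over $C$. They do not contribute to $\co^1(C)\otimes\co^3(X)$.
\end{proof}

\section{Secant lines and zero-cycles}\label{sec:secants}

Here we prove Theorem \ref{thm:main1}. Section \ref{subsec:relation} attaches to $S$ an integer $s$ which annihilates $\eta-o$, and Section \ref{subsec:degree} computes it.

Fix a non-empty $S$ as in Proposition \ref{prop:surface}, with projections $\pi:S\to C$ and $g:S\to X$. Put $h=g^*H$.

\subsection{The secant lines to the fibres}\label{subsec:relation}

Let $b:B\to S\times S$ be the blow-up of the diagonal, with exceptional divisor $E$. Let $q:B\to S^{[2]}$ be the double cover of the Hilbert scheme of length-$2$ subschemes. Set
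\[
D:=b^*(\pi\times\pi)^*\Delta_C\qquad\text{and}\qquad\widetilde W:=D-E.
\]

\begin{lem}\label{lem:W}
There is an effective divisor $W$ on $S^{[2]}$ with $q^*W=\widetilde W$. For every $\xi$ in its support $|W|$, the map $g|_\xi:\xi\to X$ is a closed embedding.
\end{lem}

\begin{proof}
Let $t$ be a local coordinate on $C$ and $e$ a local equation of $E$. Near $E$, the divisor $\widetilde W$ is defined by the regular function $(t(\pi(y))-t(\pi(z)))/e$, where $(y,z)\in S\times S$. On $E=\PP(T_S)$ this function vanishes exactly at the tangent directions killed by $d\pi$. As $\pi$ is non-constant on each component of $S$, the divisor $\widetilde W$ is effective and contains no component of $E$. It is invariant under the exchange of the factors, and $q$ is \'etale outside $E$. So it descends to a divisor $W$.

The same description shows that every $\xi\in|W|$ is contained, as a scheme, in a fibre $\{c\}\times X$. This gives the second assertion.
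\end{proof}

Let $\kv$ be the rank-$2$ bundle on $S^{[2]}$ with fibre $\co^0(\xi,\ko_\xi(h))$ at $\xi$. By Lemma \ref{lem:W}, the evaluation map $V^\vee\otimes\ko\to\kv$ is surjective on $|W|$. Dualizing, we get an exact sequence of vector bundles on $|W|$,
\begin{equation}\label{eqn:Q}
0\longrightarrow\kv^\vee\longrightarrow V\otimes\ko\longrightarrow\kq\longrightarrow0,
\end{equation}
where $\kq$ has rank $3$ and $\PP(\kv^\vee_\xi)$ is the line spanned by $g(\xi)$. Define
\[
w:=c_3(\kq)\cap[W]\in\CH_0(|W|)\qquad\text{and}\qquad s:=\deg w.
\]
Thus $s$ counts the secant lines to the fibres of $\pi$ through a general point of $\PP^4$.

\begin{prop}\label{prop:relation}
We have $s(\eta-o)=0$ in $\CH_0(X_L)$.
\end{prop}

\begin{proof}
The universal subscheme is finite and flat of degree $2$ over $|W|$. Pulling back to it and pushing forward to $X$ defines a map $\rho:\CH_0(|W|)\to\CH_0(X)$, compatible with field extensions. Since $\CH_0(X)=\ZZ\,o$, we have $\rho(w)=2s\,o$, and the same equality holds over $L$.

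We now compute $\rho(w_L)$ in a second way. A vector of $V\otimes L$ representing $\eta$ gives a section of $\kq_L$. It vanishes at those $\xi$ for which $\eta$ lies on the line spanned by $g(\xi)$. By the construction of the localized top Chern class \cite[Sect.\ 14.1]{F}, the class $w_L$ is represented by a zero-cycle $\sum_i n_i\xi_i$ supported on this zero locus. No transversality is required for this.

Let $L_i$ be the residue field of $\xi_i$. The point $\eta$ does not lie on $g(\xi_i)$, because $g(S)$ is a proper closed subset of $X$ defined over $\CC$. Apply Lemma \ref{lem:zero}(ii) over $L_i$ and push forward to $X_L$. This gives $\rho(\xi_i)=[L_i:L](3o-\eta)$. Summing over $i$, we obtain
\[
2s\,o=\rho(w_L)=s(3o-\eta).\qedhere
\]
\end{proof}

\subsection{The number of secant lines}\label{subsec:degree}

Let $l\subseteq X$ be a line and $c\in C$ a point. The groups $\co^4(X,\ZZ)$ and $\co^2(X,\ZZ)$ are generated by $l$ and $H$. So there are integers $d$ and $k$ with
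\[
[S]=d\,[C\times l]+k\,[\{c\}\times H]+\zeta.
\]
Here $d$ is the degree of $h$ on a fibre of $\pi$, and $h^2=3k$. Write $K=K_S$ and $\kappa=\pi^*K_C$.

\begin{prop}\label{prop:degree}
We have
\begin{equation}\label{eqn:s}
s=2kd+h\cdot\kappa-h\cdot(h+K)-\tfrac12\zeta^2.
\end{equation}
In particular, $s\equiv\deg\varphi^*\theta\pmod2$.
\end{prop}

\begin{proof}
Let $h_1,h_2$ be the pull-backs of $h$ to $B$ from the two factors. Evaluation at the first point gives an exact sequence
\[
0\longrightarrow\ko_B(h_2-E)\longrightarrow q^*\kv\longrightarrow\ko_B(h_1)\longrightarrow0.
\]
By \eqref{eqn:Q}, $c(\kq)$ is the restriction of $c(\kv^\vee)^{-1}$. Therefore
\[
2s=(D-E)\cdot\sum_{i=0}^3h_1^{i}(h_2-E)^{3-i}.
\]
On $E$ both $h_1$ and $h_2$ restrict to the pull-back of $h$, and $h_1^3=h_2^3=0$. So
\begin{equation}\label{eqn:expand}
2s=(D-E)\cdot\left(h_1^2h_2+h_1h_2^2-6h^2E+4hE^2-E^3\right).
\end{equation}

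The Segre class of the diagonal $\Delta\subseteq S\times S$ is $c(T_S)^{-1}=1+K+(K^2-c_2(S))$. By \cite[Cor.\ 4.2.2]{F},
\[
b_*E=0,\qquad b_*E^2=-\Delta,\qquad b_*E^3=\Delta_*K,\qquad E^4=c_2(S)-K^2.
\]
The divisor $(\pi\times\pi)^*\Delta_C$ restricts to $-\kappa$ on $\Delta$, and to a fibre of $\pi$ on $\{y\}\times S$. Hence $Dh_1^2h_2=Dh_1h_2^2=3kd$. Substituting in \eqref{eqn:expand}, we get
\begin{equation}\label{eqn:2s}
2s=6kd+4h\kappa+K\kappa-6h^2-4hK-K^2+c_2(S).
\end{equation}

Next we use that $S$ is embedded in $C\times X$. Since $c(T_X)=1+2H+4H^2-2H^3$, the normal bundle $N$ of $S$ satisfies
\[
c(N)=(1+2h+4h^2)(1-\kappa)\left(1+K+K^2-c_2(S)\right).
\]
The self-intersection formula $[S]^2=c_2(N)$ thus reads
\begin{equation}\label{eqn:self}
2kd+\zeta^2=4h^2+2hK-2h\kappa-K\kappa+K^2-c_2(S).
\end{equation}
Adding \eqref{eqn:2s} and \eqref{eqn:self} gives $2s+2kd+\zeta^2=6kd+2h\kappa-2h^2-2hK$, which is \eqref{eqn:s}.

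Finally, $h\cdot\kappa=d\deg K_C$ is even, and $h\cdot(h+K)$ is even by Riemann--Roch on $S$. The congruence follows from \eqref{eqn:zeta}.
\end{proof}

\begin{remark}\label{rmk:lines}
As a check, let $S\to C$ be a non-constant family of lines. The secant lines stay inside the surface $g(S)$, so $s=0$. Also $d=1$ and $h\cdot(h+K)=\deg K_C$. Formula \eqref{eqn:s} then gives $\frac12\zeta^2=2k$. This agrees with the fact that $\theta$ restricts on the Fano surface to twice the class of the curve of lines meeting a given line \cite{CG}.
\end{remark}

\subsection{The end of the proof of Theorem \ref{thm:main1}}\label{subsec:end}

Assume (a). Some irreducible component of the given curve has odd degree; let $\varphi:C\to J$ be its normalization. By \eqref{eqn:zeta} we have $\zeta\neq0$, so the surface $S$ of Proposition \ref{prop:surface} is non-empty. By Propositions \ref{prop:relation} and \ref{prop:degree}, the class $\eta-o$ is annihilated by the odd integer $s$. It is also annihilated by $2$, by Lemma \ref{lem:zero}(i). Hence $\eta=o$, and (b) holds.

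If (b) holds, then $\theta^4/4!$ is algebraic by Theorem \ref{thm:Voisin}. Beckmann and de Gaay Fortman \cite[Thm.\ 1.1]{BF} proved that a principally polarized complex abelian variety whose minimal class is algebraic satisfies the integral Hodge conjecture for one-cycles. This gives (c).

If (c) holds, then $\theta^4/4!$ is the class of a one-cycle of degree $\theta^5/4!=5$. One of its components has odd degree, which is (a).\qed

\section{Elliptic curves and hyperplane sections}\label{sec:elliptic}

\subsection{Abelian subvarieties}\label{subsec:abelian}

Theorem \ref{thm:main1} applies whenever $J$ splits, as a polarized abelian variety, up to an isogeny of odd degree.

\begin{cor}\label{cor:sub}
Assume that $J$ contains an abelian subvariety $0\neq A\neq J$ such that $\theta|_A$ has type $(d_1,\dots,d_a)$ with all $d_i$ odd. Then $X$ is universally $\CH_0$-trivial.
\end{cor}

\begin{proof}
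The complementary abelian subvariety satisfies the same hypothesis, because $\theta$ is unimodular. So we may assume that $a=\dim A$ is $1$ or $3$. Put $m=d_a$ and choose a symplectic basis $e_i,f_i$ of $\co_1(A,\ZZ)$ with $\theta(e_i,f_i)=d_i$. The sublattice spanned by the $e_i$ and the $(m/d_i)f_i$ defines an isogeny $A'\to A$ under which $\theta$ pulls back to $m\theta'$, with $\theta'$ principal.

As $a\leq3$, the pair $(A',\theta')$ is a product of Jacobians, so its minimal class is the class of a curve. The push-forward of this curve to $J$ has degree $am$, which is odd.
\end{proof}

When $A$ has dimension $2$ or $3$, both factors are isogenous to products of Jacobians, and Theorem \ref{thm:Voisin} already suffices. For an elliptic curve it does not. In that case we also learn something about the complementary fourfold.

\begin{cor}\label{cor:fourfold}
Assume that $J$ contains an elliptic curve of degree $\ell$ prime to $6$, with complementary abelian fourfold $A$. Let $(A',\theta')$ be a principally polarized abelian fourfold with an isogeny $A'\to A$ of degree prime to $6$. Then $A'$ satisfies the integral Hodge conjecture for one-cycles.
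\end{cor}

\begin{proof}
The norm map $J\to A$ restricts to multiplication by $\ell$ on $A$. Hence there are homomorphisms $i:A'\to J$ and $p:J\to A'$ such that $p\circ i$ is multiplication by an integer $n$ prime to $6$. Let $\gamma=\theta'^3/6$. The Hodge class $i_*\gamma$ is algebraic by Theorem \ref{thm:main1}, and so is $p_*i_*\gamma=n^2\gamma$. Since $6\gamma$ is algebraic, $\gamma$ is algebraic. Now apply \cite[Thm.\ 1.1]{BF}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}\label{subsec:density}

We use the infinitesimal density argument of Green \cite[Sect.\ 5.3.4]{V3}, in the form in which Colombo and Pirola \cite{CP} applied it to abelian subvarieties. Let $\{X_t\}_{t\in U}$ be an algebraic family of smooth cubic threefolds over a smooth connected base.

\begin{lem}\label{lem:density}
Assume that, for some $t\in U$ and some $\omega\in\co^{2,1}(X_t)$, the map $\overline\nabla\omega:T_tU\to\co^{1,2}(X_t)$ is surjective. Then $U$ contains a dense countable union of subvarieties of codimension $4$ along which $J(X_t)$ contains an elliptic curve of degree prime to $6$.
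\end{lem}

\begin{proof}
The hypothesis holds on a dense Zariski open subset of $U$. Take $t$ in this subset and a small ball around it, over which we identify the groups $\co^3(X_{t'},\ZZ)$ with a lattice $\Lambda$. Let $\Phi$ be the natural map from the total space of the Hodge bundle $\mathcal{H}^{2,1}$ to $\Lambda_\CC$. The hypothesis says that $\Phi$ is a submersion near $(t,\omega)$.

Choose $u_0,v_0\in\Lambda$ with $u_0\cdot v_0=1$. The vectors
\[
\tfrac1n(u+\sqrt{-1}\,v),\qquad n\geq1,\quad u\in u_0+6\Lambda,\quad v\in v_0+6\Lambda,
\]
are dense in $\Lambda_\CC$. So one of them equals $\Phi(t',\omega')$, with $(t',\omega')$ as close to $(t,\omega)$ as we wish. Then $\Pi=\langle u,v\rangle$ is a sub-Hodge structure at $t'$. Its saturation defines an elliptic curve in $J(X_{t'})$ whose degree divides $u\cdot v\equiv1\pmod6$.

Near $(t',\omega')$, the set $\Phi^{-1}(\Pi_\CC)$ is smooth of dimension $\dim U+5-8$. It projects onto the germ of the locus where $\Pi$ remains a sub-Hodge structure, with one-dimensional fibres. This germ therefore has codimension $4$. It is a branch of the algebraic locus where $J(X_t)$ contains an elliptic curve of the given degree.
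\end{proof}

Let $X$ have equation $G(x_1,\dots,x_5)=0$, and let $R$ be the Jacobian ring of $G$. By Griffiths' theory \cite[Ch.\ 6]{V3}, we have $\co^{2,1}(X)=R^1$ and $\co^{1,2}(X)=R^4$. A first-order deformation $G+\epsilon G'$ acts by multiplication by $G'$, up to a non-zero constant.

Take $G=\sum_ix_i^3$ and $\omega=\sum_ix_i$, so that $R=\CC[x_1,\dots,x_5]/(x_1^2,\dots,x_5^2)$. The monomials $m_j=\prod_{i\neq j}x_i$ form a basis of $R^4$, and $x_i\omega^3=6\sum_{j\neq i}m_j$. These five elements are linearly independent. Thus
\begin{equation}\label{eqn:Lef}
\omega^3R^1=R^4.
\end{equation}
In particular $\omega R^3=R^4$. Lemma \ref{lem:density}, applied to the family of all smooth cubic threefolds, together with Theorem \ref{thm:main1}, proves (i).

For (ii), keep the same $G$ and $\omega$, and consider the cubic form $F=G+x_0Q$, where $Q$ is a quadratic form in $x_1,\dots,x_5$. Moving the hyperplane $x_0=0$ to $x_0=\epsilon\mu$, with $\mu\in R^1$, deforms $G$ to $G+\epsilon\mu Q$. If $Q=\omega^2$ in $R^2$, then $\overline\nabla\omega$ is surjective on the family of hyperplane sections of $\{F=0\}$, by \eqref{eqn:Lef}.

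We can also arrange that $F$ vanishes on a plane. Choose a line $l\subseteq X$ of the first type, so that the partial derivatives of $G$ span $\co^0(l,\ko_l(2))$ (see \cite[Sects.\ 6 and 7]{CG}). Adding a combination of them to $\omega^2$, we obtain a form $Q$ with $Q=\omega^2$ in $R^2$ and $Q|_l=0$. Then $F$ vanishes on the plane spanned by $l$ and $(1:0:\dots:0)$.

The hypothesis of Lemma \ref{lem:density} is a Zariski open condition on pairs consisting of a cubic form in six variables and a hyperplane with smooth section. The space of all such forms is irreducible, and so is the space of those vanishing on some plane. Both contain $F$, and the general member of each defines a smooth fourfold. Hence the lemma applies to the hyperplane sections of a general member of either space. As $(\PP^5)^\vee$ has dimension $5$, this proves (ii).\qed

\begin{remark}\label{rmk:fourfolds}
Let $\Gamma\subseteq(\PP^5)^\vee$ be one of the curves in Theorem \ref{thm:main2}(ii). The corresponding family of hyperplane sections covers $Y$ with degree $\deg\Gamma$, and its smooth fibres over complex points are universally $\CH_0$-trivial. To deduce the same for $Y$, it would be enough to know two more things for some $\Gamma$: that $\deg\Gamma$ is odd, and that the generic fibre is universally $\CH_0$-trivial over the non-closed field $\CC(\Gamma)$. We have proved neither, and we do not know whether such a curve exists.
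\end{remark}

\begin{thebibliography}{KKPY}

\bibitem[ACP]{ACP} A.~Auel, J.-L.~Colliot-Th\'el\`ene, R.~Parimala, \emph{Universal unramified cohomology of cubic fourfolds containing a plane}, in: Brauer groups and obstruction problems, Progr.\ Math.\ 320, Birkh\"auser (2017).

\bibitem[BF]{BF} T.~Beckmann, O.~de Gaay Fortman, \emph{Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties}, Compos.\ Math.\ {\bf 159} (2023).

\bibitem[CG]{CG} C.H.~Clemens, P.~Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann.\ of Math.\ {\bf 95} (1972).

\bibitem[CP]{CP} E.~Colombo, G.P.~Pirola, \emph{Some density results for curves with non-simple Jacobians}, Math.\ Ann.\ {\bf 288} (1990).

\bibitem[EFS]{EFS} P.~Engel, O.~de Gaay Fortman, S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

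\bibitem[F]{F} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer (1998).

\bibitem[HT]{HT} B.~Hassett, Y.~Tschinkel, \emph{Rational curves on holomorphic symplectic fourfolds}, Geom.\ Funct.\ Anal.\ {\bf 11} (2001).

\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[Kl]{Kl} S.~Kleiman, \emph{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ.\ Math.\ IH\'ES {\bf 36} (1969).

\bibitem[Ku]{Ku} A.~Kuznetsov, \emph{Derived categories of cubic fourfolds}, in: Cohomological and geometric approaches to rationality problems, Progr.\ Math.\ 282, Birkh\"auser (2010).

\bibitem[MS]{MS} E.~Macr\`i, P.~Stellari, \emph{Fano varieties of cubic fourfolds containing a plane}, Math.\ Ann.\ {\bf 354} (2012).

\bibitem[O]{O} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint (2026), github.com/openai/math.

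\bibitem[Si]{Si} S.K.~Singh, \emph{Rationality of cubic fourfolds containing a plane}, arXiv:2611.39155.

\bibitem[TZ]{TZ} Y.~Tschinkel, Z.~Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\bibitem[V1]{V1} C.~Voisin, \emph{Abel--Jacobi map, integral Hodge classes and decomposition of the diagonal}, J.\ Algebraic Geom.\ {\bf 22} (2013).

\bibitem[V2]{V2} C.~Voisin, \emph{On the universal $\CH_0$ group of cubic hypersurfaces}, J.\ Eur.\ Math.\ Soc.\ {\bf 19} (2017).

\bibitem[V3]{V3} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge Univ.\ Press (2003).

\end{thebibliography}

\end{document}
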